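\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ep}{\epsilon}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Bbl}{\mathbb{B}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Bv}{\mathbf{B}}
\newcommand{\Rv}{\mathbf{R}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Wb}{\bar{W}}
\newcommand{\Wr}{\mathring{W}}
\newcommand{\Kr}{\mathring{K}}
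\newcommand{\dtau}{\partial_\tau}
\newcommand{\ex}{\mathrm{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\step}[1]{\bigskip\noindent\underline{\textit{#1}}}

\begin{document}

\title[Stable Spacelike Singularities in Vacuum Collapse]{Stable Formation of Spacelike Singularities in Vacuum Gravitational Collapse in Spacetime Dimensions $n\geq11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every spacetime dimension $n\geq11$, we construct an open set of complete, asymptotically flat vacuum initial data on $\Rbb^{n-1}$ that contain no trapped surfaces, and whose developments contain trapped spheres and a spacelike singularity. The singularity is crushing and asymptotically pointwise Kasner, and the Kretschmann scalar blows up along every causal curve that approaches it. No symmetry or analyticity is assumed. Along the way, we prove that every sub-critical vacuum Kasner singularity is stable under perturbations that are small only on a ball.
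\end{abstract}

\maketitle

\section{Introduction}
By Penrose's theorem \cite{Penrose}, a development of asymptotically flat vacuum data that contains a trapped surface is geodesically incomplete. The theorem does not say how the spacetime ends. The classical picture, drawn from the Schwarzschild and Oppenheimer--Snyder \cite{OS} solutions, is that of a spacelike boundary at which curvature diverges. Rotation changes this picture near timelike infinity, where Dafermos and Luk \cite{DL} found a null boundary. It is nevertheless conjectured that generic one-ended collapse also produces a spacelike singular piece; see \cite[Conjecture 1.1]{VdM} and the references there. This raises a basic question:
\begin{quote}
\textit{Is there an open set of regular, asymptotically flat vacuum data whose developments contain a spacelike singularity?}
\end{quote}
To our knowledge, no such set has been exhibited in any dimension.

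The expected form of the singularity depends on the spacetime dimension $n$. For $n=4$, Belinskii, Khalatnikov and Lifshitz \cite{BKL} predicted endless oscillations. Demaret, Henneaux and Spindel \cite{DHS} found that the same heuristics allow stable quiescent behavior in vacuum once $n\geq11$. Fournodavlos, Rodnianski and Speck \cite{FRS} confirmed this for data on a torus that are close to Kasner data everywhere. Their gauge involves an elliptic equation on the whole slice, and so their theorem says nothing about an isolated system.

Localized results are known in the presence of a scalar field. Beyer and Oliynyk \cite{BO} proposed to use the scalar field as the time function, which synchronizes the singularity and keeps the equations hyperbolic. Beyer, Oliynyk and Zheng \cite{BOZ} treated the whole sub-critical range with this clock for $n=4$, and Zheng \cite{Zheng} did so for all $n\geq4$. These theorems require a non-trivial scalar field. Franco-Grisales \cite{FG}, who proved a localized formation theorem for the Einstein--nonlinear scalar field equations with $n=4$ in a matter-independent gauge, singles out vacuum with $n\geq11$ as a case to which it is not clear how to extend them.

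Our starting point is that the clock of \cite{BO,BOZ,Zheng} works because it solves the wave equation. It does not need to gravitate. Using a test field as the clock, we answer the question above affirmatively for all $n\geq11$.

\subsection{The Einstein vacuum equations}
Throughout, $d=n-1$. \textit{Vacuum data} consist of a smooth Riemannian $d$-manifold $(\Sigma,h)$ and a smooth symmetric tensor $k$ satisfying
\begin{equation}\label{constraints}
    R_h-|k|^2+(\tr k)^2=0,\qquad \nabla^jk_{ij}-\nabla_i\tr k=0.
\end{equation}
They have a maximal globally hyperbolic development $(M,g)$ with $\Ric_g=0$, into which every globally hyperbolic vacuum development embeds \cite{CBG}. Our sign convention is that $\tr k>0$ means contraction towards the future.

A closed hypersurface $S\subset\Sigma$ with outward mean curvature $H$ has the future null expansions
\begin{equation*}
    \Theta_\pm=\pm H-\tr_Sk.
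\end{equation*}
It is \textit{trapped} if both are negative everywhere, and \textit{antitrapped} if both are positive everywhere.

\subsection{Kasner spacetimes}
With the singularity placed in the future, at $\tau=\infty$, the Kasner metrics are
\begin{equation}\label{Kasner}
    -\ex^{-2\tau}d\tau^2+\sum_{A=1}^d\ex^{-2q_A\tau}(dx^A)^2,\qquad \sum_Aq_A=\sum_Aq_A^2=1.
\end{equation}
The exponents are \textit{sub-critical} if, for some $\sigma>0$,
\begin{equation}\label{subcrit}
    q_A+q_B-q_C\leq1-4\sigma\quad\text{for all $A,B,C$ with $A\neq B$}.
\end{equation}
The case $C=B$ gives $q_A\leq1-4\sigma$. Sub-critical vacuum exponents exist if and only if $n\geq11$ \cite{DHS,FRS}.

\subsection{Related works}
Christodoulou \cite{Chr09} proved that trapped surfaces form dynamically in vacuum. Li and Yu \cite{LiYu} constructed complete asymptotically flat Cauchy data with this property, and Chen and Klainerman \cite{CK} recently gave a direct and more general construction. These works do not describe the singularity.

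Spacelike singularities arising in collapse have been studied for matter models in spherical symmetry; see Christodoulou \cite{Chr91} and Van de Moortel \cite{VdM}. In vacuum, Alexakis and Fournodavlos \cite{AF} proved the stability of the Schwarzschild singularity under polarized axisymmetric perturbations of data inside the black hole. Vacuum solutions without symmetry have been constructed from data on the singularity, in the analytic class for $n\geq11$ \cite{DHRW} and in the smooth class for $n=4$ \cite{FL,AtF}. Such constructions do not give stability. Stable singularity formation on closed slices is proved in \cite{RS,FRS,OPR}.

\subsection{A rough version of the main theorem}
\begin{thm}[Stable vacuum collapse to a spacelike singularity]\label{rough}
Let $n\geq11$. There is a smooth, complete, asymptotically flat vacuum data set $(\Rbb^{n-1},h_*,0)$ such that all vacuum data sufficiently close to it have the following properties. They contain no trapped, antitrapped or marginally trapped surface. Their maximal development contains a trapped sphere. Part of its future boundary is a spacelike, asymptotically pointwise Kasner singularity, at which the mean curvature and the Kretschmann scalar blow up.
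\end{thm}

The precise statement is Theorem~\ref{main-thm}. The localized stability of all sub-critical vacuum Kasner metrics is Corollary~\ref{Kasner-cor}.

\begin{rem}
We describe an open piece of the future boundary. We make no claim about the rest of the boundary, about completeness of null infinity, or about dimensions $n\leq10$.
\end{rem}

\subsection{Overview of the proof}
The proof has three parts.

\step{Localized stability in harmonic time.}
As in \cite{BOZ,Zheng}, we use a time function solving the wave equation, zero shift, and the Fermi--Walker frame of \cite{FRS}. We also follow \cite{BOZ,Zheng} in using two versions of the equations: transport equations at low order, and a symmetric hyperbolic system at high order. In our variables the system is autonomous and quadratic, its symmetrizer is diagonal, and its characteristic speeds do not exceed the speed of light. The two levels are linked by interpolation, as in \cite{RS,FRS}. The hyperbolicity of harmonic slicing goes back to \cite{CBR}, and related symmetric systems appear in \cite{AY,FS}. Harmonic time was used to simulate singularities numerically in \cite{Garfinkle}.

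\step{A vacuum core that collapses quickly.}
In place of the homogeneous dust ball of \cite{OS}, we take a geodesic ball in a scalar-flat product $\Sbb^{d-3}\times\Hbb^3$, with $k=0$. The sphere collapses and the hyperbolic factor expands. The limiting Kasner exponents are sub-critical for $d\geq10$. The main estimate says that light covers less than $7/8$ of the initial radius of the sphere before the singularity forms. The domain of dependence of the unit ball therefore contains an open piece of the singularity.

\step{An exterior without trapped surfaces.}
The unit ball is small enough that its concentric spheres are convex and have positive scalar curvature. This allows us to extend it by Bartnik's parabolic method \cite{Bartnik,SW,ST} to a scalar-flat, asymptotically flat metric on $\Rbb^d$ that is foliated by mean convex spheres. The foliation excludes trapped surfaces, for the data and for their perturbations.

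\section{Preliminaries}

\subsection{Index conventions}
Indices $i,j$ refer to spatial coordinates and $A,B,C,D$ to a spatial orthonormal frame. They run from $1$ to $d$, and repeated tensor indices are summed. Round brackets denote symmetrization, and $\af$ is a spatial multi-index. We write $X*Y$ for a bilinear expression with constant coefficients depending only on $d$, and $e*\partial X$ for a constant linear combination of the derivatives $e_AX=e_A^i\partial_iX$.

\subsection{Domains and norms}
Let $\Bbl_r=\{x\in\Rbb^d:|x|\leq r\}$. A \textit{radius function} is a smooth function $\rho$ on $[0,\infty)$ with $\rho'<0$ and $\rho_\infty:=\lim_{\tau\to\infty}\rho(\tau)>0$. For an interval $I\subset[0,\infty)$, we define the truncated cones
\begin{equation*}
    \Omega_I=\{(\tau,x):\tau\in I,\ |x|\leq\rho(\tau)\},\qquad \Omega=\Omega_{[0,\infty)}.
\end{equation*}
Smooth always means smooth up to the boundary. We write $\|u\|_m$ and $|u|_m$ for the $H^m$ and $C^m$ norms of $u(\tau,\cdot)$ on $\Bbl_{\rho(\tau)}$. The calculus inequalities of Appendix~\ref{calculus} hold with constants independent of $\tau$. We fix an integer $s>d/2+1$, so that $|u|_1\lesssim\|u\|_s$.

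\section{Frame Formalism of the Vacuum Equations}

\subsection{Time slicing gauge and frame}
We consider vacuum metrics
\begin{equation}\label{gauge}
    g=-N^2d\tau^2+h_{ij}dx^idx^j,\qquad \Box_g\tau=0,
\end{equation}
with $N>0$ and $\tau$ increasing to the future. Then $k=-\frac{1}{2N}\dtau h$, and the wave equation for $\tau$ is equivalent to $\dtau(\sqrt{\det h}/N)=0$. We transport a spatial orthonormal frame by
\begin{equation}\label{FW}
    \dtau E_A^i=Nk_{AB}E_B^i,
\end{equation}
which preserves orthonormality. In this frame, the vacuum equations consist of \eqref{constraints} and
\begin{equation}\label{ADM}
    \dtau k_{AB}=-\nabla_A\nabla_BN+N\bigl(R_{AB}+(\tr k)k_{AB}\bigr),
\end{equation}
where $\nabla$ and $R_{AB}$ are the connection and the Ricci tensor of $h$.

\subsection{Equations for lower order terms}
Define the rescaled variables
\begin{gather*}
    e_A=NE_A,\qquad K_{AB}=Nk_{AB},\qquad \theta=K_{AA},\qquad P_{AB}=\theta\delta_{AB}-K_{AB},\\
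    U_A=e_A\log N,\qquad [e_A,e_B]=c_{ABC}e_C.
\end{gather*}
Equations \eqref{gauge} and \eqref{FW} give
\begin{equation}\label{ev-e}
    \dtau\log N=-\theta,\qquad \dtau e_A^i=-P_{AB}e_B^i.
\end{equation}
Differentiating the definitions of $U$ and $c$ in time and using \eqref{ev-e}, we obtain
\begin{align}
    \dtau U_A&=-P_{AB}U_B-e_A\theta,\label{ev-U}\\
    \dtau c_{ABC}&=-P_{AD}c_{DBC}-P_{BD}c_{ADC}+P_{CD}c_{ABD}+e_BP_{AC}-e_AP_{BC}.\label{ev-c}
\end{align}

\subsection{Equations for the highest order terms}
Set
\begin{equation*}
    \gamma_{ABC}=N\,h(\nabla_{E_A}E_B,E_C)=-\gamma_{ACB},\qquad V_B=U_B+\gamma_{CBC},\qquad Z=(\gamma,V).
\end{equation*}
Since $\nabla$ is torsion free,
\begin{equation}\label{c-gamma}
    c_{ABC}=\gamma_{ABC}-\gamma_{BAC}+U_A\delta_{BC}-U_B\delta_{AC}.
\end{equation}
By the Koszul formula, $\gamma$ is determined by $\gamma_{ABC}-\gamma_{BAC}$. Hence $(c,U)\mapsto Z$ is a linear isomorphism with constant coefficients.

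Writing out covariant derivatives and curvature in the frame, and using $Ne_A(X/N)=e_AX-U_AX$, we find
\begin{equation}\label{geom}
\begin{aligned}
    N^2\nabla_Ak_{BC}&=e_AK_{BC}+K*Z,& N\nabla_A\nabla_BN&=e_AU_B+Z*Z,\\
    N^2R_{ABCD}&=e*\partial Z+Z*Z,& N^2R_{AB}&=e_C\gamma_{ABC}-e_A\gamma_{CBC}+Z*Z.
\end{aligned}
\end{equation}

\begin{lem}\label{system}
Every vacuum solution in the gauge \eqref{gauge}--\eqref{FW} satisfies
\begin{align}
    \dtau K_{AB}&=e_C\gamma_{(AB)C}-e_{(A}V_{B)}+Z*Z,\label{ev-K}\\
    \dtau\gamma_{ABC}&=e_CK_{AB}-e_BK_{AC}+K*Z,\label{ev-gamma}\\
    \dtau V_B&=-e_AK_{AB}+K*Z.\label{ev-V}
\end{align}
\end{lem}

\begin{proof}
In $\dtau(Nk_{AB})$, the term containing $\dtau N$ cancels the last term of \eqref{ADM}. Therefore
\begin{equation}\label{K-exact}
    \dtau K_{AB}=N^2R_{AB}-N\nabla_A\nabla_BN.
\end{equation}
Inserting \eqref{geom} and symmetrizing gives \eqref{ev-K}. By \eqref{ev-U}--\eqref{c-gamma},
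\begin{equation*}
    \dtau(\gamma_{ABC}-\gamma_{BAC})=e_AK_{BC}-e_BK_{AC}+K*Z.
\end{equation*}
The array $X_{ABC}=e_CK_{AB}-e_BK_{AC}$ is antisymmetric in $B,C$ and satisfies $X_{ABC}-X_{BAC}=e_AK_{BC}-e_BK_{AC}$. This proves \eqref{ev-gamma}. Adding its trace to \eqref{ev-U} yields
\begin{equation*}
    \dtau V_B=e_AK_{AB}-2e_B\theta+K*Z.
\end{equation*}
By \eqref{geom}, the momentum constraint reads $e_B\theta=e_AK_{AB}+K*Z$, and \eqref{ev-V} follows.
\end{proof}

\subsection{Symmetrization}
Let $W=(e,K,\gamma,V)$. It takes values in the space of arrays with $K_{AB}=K_{BA}$ and $\gamma_{ABC}=-\gamma_{ACB}$, on which we use the inner product defined by
\begin{equation*}
    |W|^2=|e|^2+|K|^2+\tfrac12|\gamma|^2+|V|^2.
\end{equation*}
The equation for $e$ and \eqref{ev-K}--\eqref{ev-V} take the form
\begin{equation}\label{SH}
    \dtau W=e_C^i\Bv^C\partial_iW+Q(W,W),
\end{equation}
with constant linear maps $\Bv^C$ and a constant symmetric bilinear map $Q$.

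\begin{lem}\label{symm}
Each $\Bv^C$ is symmetric, and $|\langle W,\xi_C\Bv^CW\rangle|\leq|\xi||W|^2$ for all $\xi\in\Rbb^d$.
\end{lem}

\begin{proof}
Put $L_{AB}=\gamma_{ABC}\xi_C-V_A\xi_B$, and define $L'$ in the same way from a second array $W'$. From \eqref{ev-K}--\eqref{ev-V},
\begin{equation*}
    \langle W',\xi_C\Bv^CW\rangle=K'_{AB}L_{AB}+K_{AB}L'_{AB},
\end{equation*}
which is symmetric. The antisymmetry of $\gamma$ makes the two terms of $L$ orthogonal and gives $|L|^2\leq|\xi|^2(\frac12|\gamma|^2+|V|^2)$. Hence $2|K||L|\leq|\xi||W|^2$.
\end{proof}

From now on, $q_A$ and $\sigma$ satisfy \eqref{Kasner} and \eqref{subcrit}, and we set
\begin{equation*}
    \Kr=\diag(q_1,\dots,q_d),\qquad \Wr=(0,\Kr,0,0).
\end{equation*}
As $Q$ contains no term $K*K$, the constant $\Wr$ solves \eqref{SH}. Let $\Lambda$ be the operator norm of $2Q(\Wr,\cdot)$.

\section{Local Existence and Continuation}

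Fix a radius function $\rho$. \textit{Gauged data} at time $T$ consist of vacuum data $(h,k)$, a positive function $N$ and an orthonormal frame $E_A$, all smooth on $\Bbl_{\rho(T)}$. They determine $W(T)$. A \textit{gauged solution} on $\Omega_I$ is a smooth vacuum metric with a frame satisfying \eqref{gauge}, \eqref{FW} and
\begin{equation}\label{spacelike}
    \Bigl(\sum_A\bigl(e_A^ix^i/|x|\bigr)^2\Bigr)^{1/2}+\rho'(\tau)<0\quad\text{on }|x|=\rho(\tau).
\end{equation}
Since $N^2g^{-1}=-\dtau\otimes\dtau+e_A\otimes e_A$, condition \eqref{spacelike} says that the lateral boundary is spacelike. Near that boundary, $|x|-\rho(\tau)$ strictly decreases along past directed causal curves. Such a curve therefore cannot reach the lateral boundary from inside.

As in \cite{Zheng}, we obtain local solutions from a wave gauge reduction. This avoids propagating the constraints of \eqref{SH}.

\begin{lem}\label{local}
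Gauged data at time $T$ that satisfy \eqref{spacelike} generate a gauged solution on $\Omega_{[T,T+\ep]}$ for some $\ep>0$.
\end{lem}

\begin{proof}
Extend the data smoothly to a slightly larger ball, without imposing the constraints on the added part. We use the classical local theory in wave coordinates \cite{CB}, \cite[Ch.~14]{Ringstrom}. The reduced Einstein equations have a smooth Lorentzian solution $g$ near $\Bbl_{\rho(T)}$ that induces $(h,k)$. The gauge vector solves a homogeneous linear wave equation whose Cauchy data vanish where the constraints hold. Thus $\Ric_g=0$ in the domain of dependence of the open ball.

Solve $\Box_g\tau=0$ with initial value $T$ and initial normal derivative $1/N$. Extend $x^i$ to be constant along the gradient of $\tau$, and solve \eqref{FW}. Near $\Bbl_{\rho(T)}$, the functions $(\tau,x)$ are coordinates in which \eqref{gauge} holds. For small $\ep$, condition \eqref{spacelike} persists on $[T,T+\ep]$. The interior of $\Omega_{[T,T+\ep]}$ then lies in the domain of dependence of the open ball. So $\Ric_g=0$ there, and on its closure by continuity.
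\end{proof}

\begin{lem}\label{energy}
Let $W$ come from a gauged solution on $\Omega_I$, let $\Wb$ be a smooth solution of \eqref{SH} on $\Omega_I$, and put $D=W-\Wb$. For every $m\geq1$,
\begin{equation}\label{energy-est}
    \frac{d}{d\tau}\|D\|_m^2\leq2\bigl(\Lambda+C_m|\Wb-\Wr|_{m+1}+C_m|D|_1\bigr)\|D\|_m^2,
\end{equation}
where $C_m$ depends only on $m$, $d$, $\rho(0)$ and $\rho_\infty$.
\end{lem}

\begin{proof}
Subtracting the two equations gives
\begin{gather*}
    \dtau D=e_C^i\Bv^C\partial_iD+2Q(\Wr,D)+F,\\
    F=(e_C^i-\bar e_C^i)\Bv^C\partial_i\Wb+2Q(\Wb-\Wr,D)+Q(D,D).
\end{gather*}
Apply $\partial^\af$ with $|\af|\leq m$, pair with $2\partial^\af D$, and integrate over $\Bbl_{\rho(\tau)}$. After an integration by parts, the boundary integrand, including the contribution of the moving boundary, is
\begin{equation*}
    \rho'|\partial^\af D|^2+\bigl\langle\partial^\af D,(e_C^ix^i/|x|)\Bv^C\partial^\af D\bigr\rangle.
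\end{equation*}
It is non-positive by Lemma~\ref{symm} and \eqref{spacelike}. The term $2Q(\Wr,D)$ has constant coefficients and contributes at most $2\Lambda\|D\|_m^2$.

Now write $e=\bar e+(e-\bar e)$. The first summand is a component of $\Wb-\Wr$ and the second is a component of $D$. By \eqref{moser} and \eqref{commutator}, the $L^2$ norms of $\partial^\af F$, $[\partial^\af,e_C^i]\partial_iD$ and $(\partial_ie_C^i)\partial^\af D$ are all bounded by $C_m(|\Wb-\Wr|_{m+1}+|D|_1)\|D\|_m$.
\end{proof}

In particular, by \eqref{energy-est} and \eqref{ev-e}, a gauged solution is determined by its data.

\begin{lem}\label{continuation}
Consider a gauged solution on $\Omega_{[T_0,T)}$ with $T<\infty$. If $|W|_1$ is bounded and the left side of \eqref{spacelike} is bounded above by a negative constant, then the solution extends beyond $T$.
\end{lem}

\begin{proof}
Lemma~\ref{energy} with $\Wb=\Wr$ bounds $\|W\|_m$ for every $m$. By \eqref{SH} and \eqref{ev-e}, all spacetime derivatives of $W$ and $\log N$ are bounded. So is $\log|\det e|$, whose time derivative is $-\tr P$. The metric and the frame therefore extend smoothly and without degenerating to $\tau=T$, where they induce gauged data satisfying \eqref{spacelike}. Apply Lemma~\ref{local} to these data. The two solutions join smoothly, because \eqref{SH} and \eqref{ev-e} determine all time derivatives of $W$ and $N$ at $\tau=T$.
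\end{proof}

\section{Localized Stability}

In this section, we assume that for some $\eta>0$,
\begin{equation}\label{rho-cond}
    -\rho'(\tau)\geq\eta\,\ex^{-\sigma\tau}\quad\text{for all }\tau\geq0.
\end{equation}
Since $\Lambda$ does not depend on $m$, we may fix an integer $m>s+1$ with
\begin{equation}\label{m-fix}
    \frac{\Lambda+1}{m-s}\leq\sigma.
\end{equation}

\begin{prop}\label{late}
There exist $\delta_0,C>0$ with the following property. Let $T_0\geq0$ and $0<\delta\leq\delta_0$, and suppose that gauged data at time $T_0$ satisfy
\begin{equation}\label{late-data}
    \|W-\Wr\|_m\leq\delta,\qquad |e|_0\leq\tfrac12\eta\,\ex^{-\sigma T_0}.
\end{equation}
Then they generate a gauged solution on $\Omega_{[T_0,\infty)}$, and with $t=\tau-T_0$,
\begin{equation}\label{late-est}
\begin{gathered}
    \|W-\Wr\|_s\leq C\delta,\qquad \|e\|_s\leq\delta\ex^{-3\sigma t},\\
    \|Z\|_s+\|e*\partial W\|_s+\|\dtau K\|_s\leq C\delta\ex^{-2\sigma t}.
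\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Put $D=W-\Wr$. Let $\ep_0\in(0,1]$ be a small constant, chosen below independently of $T_0$ and $\delta$, and let $\delta_0<\ep_0$. Let $[T_0,T)$ be the largest interval on which a gauged solution exists with $\|D\|_s<\ep_0$. It is non-empty by Lemma~\ref{local}.

\step{High order.}
For small $\ep_0$, we have $C_m|D|_1\leq1$. Lemma~\ref{energy} then gives $\|D\|_m\leq\delta\ex^{(\Lambda+1)t}$. By the interpolation inequality \eqref{interp} and \eqref{m-fix},
\begin{equation}\label{s+1}
    \|D\|_{s+1}\leq C\ex^{\sigma t}.
\end{equation}

\step{Low order.}
Suppose that $\dtau u=-Mu+D*u+F$, where $M\geq4\sigma$ is a constant diagonal matrix. The domain shrinks and $H^s$ is an algebra, so for small $\ep_0$,
\begin{equation}\label{ODE-est}
    \frac{d}{d\tau}\|u\|_s^2\leq-6\sigma\|u\|_s^2+2\|u\|_s\|F\|_s.
\end{equation}
When $K=\Kr$, we have $P=\diag(1-q_A)\geq4\sigma$. Hence \eqref{ODE-est} applies to $u=e$ with $F=0$, and gives $\|e\|_s\leq\delta\ex^{-3\sigma t}$. Together with \eqref{s+1}, this yields
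\begin{equation}\label{edW}
    \|e*\partial W\|_s\leq C\delta\ex^{-2\sigma t}.
\end{equation}
Next take $u=(c,U)$ and use \eqref{ev-U}--\eqref{ev-c}. Since $c_{ABC}=0$ for $A=B$, the entries of $M$ are $1-q_A-q_B+q_C$ with $A\neq B$, and $1-q_A$. All are at least $4\sigma$ by \eqref{subcrit}. The source $F$ is bounded by \eqref{edW}, so \eqref{ODE-est} gives $\|Z\|_s\leq C\delta\ex^{-2\sigma t}$. Equation \eqref{ev-K} now gives the same bound for $\|\dtau K\|_s$. Integrating in time, we obtain $\|K-\Kr\|_s\leq C\delta$. This proves \eqref{late-est} on $[T_0,T)$.

\step{Continuation.}
Choose $\delta_0$ with $C\delta_0\leq\ep_0/2$. For small $\ep_0$, we have $P\geq3\sigma$ pointwise, and so $\dtau|e|^2\leq-6\sigma|e|^2$. Thus $|e|\leq\frac12\eta\ex^{-\sigma\tau}$, and by \eqref{rho-cond} the left side of \eqref{spacelike} is at most $-\frac12\eta\ex^{-\sigma\tau}$. If $T$ were finite, Lemma~\ref{continuation} would extend the solution beyond $T$ with $\|D\|_s<\ep_0$. Hence $T=\infty$.
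\end{proof}

We call a gauged solution $\Wb$ on $\Omega$ a \textit{reference solution} if \eqref{rho-cond} holds and $\|\Wb-\Wr\|_m\to0$ as $\tau\to\infty$. It need not be close to a Kasner solution initially.

\begin{thm}\label{stability}
Let $\Wb$ be a reference solution. For every $\ep>0$, there exists $\delta>0$ such that gauged data at $\tau=0$ with $\|W-\Wb\|_m<\delta$ generate a gauged solution on $\Omega$. For all $\tau\geq0$, it satisfies $\|W-\Wb\|_s\leq\ep$ and
\begin{equation}\label{decay}
    \|e\|_s\lesssim\ex^{-3\sigma\tau},\qquad \|Z\|_s+\|e*\partial W\|_s+\|\dtau K\|_s\lesssim\ex^{-2\sigma\tau}.
\end{equation}
\end{thm}

\begin{proof}
With $C$ and $\delta_0$ as in Proposition~\ref{late}, fix $0<\delta_1\leq\delta_0$ such that $(C+1)\delta_1\leq\ep$. For large $\tau$ we have $\bar P\geq3\sigma$, and hence $|\bar e|_0\lesssim\ex^{-3\sigma\tau}$. We may therefore choose $T_0$ so that
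\begin{equation*}
    \|\Wb-\Wr\|_m\leq\tfrac12\delta_1\quad\text{and}\quad|\bar e|_0\leq\tfrac14\eta\,\ex^{-\sigma\tau}\qquad\text{for }\tau\geq T_0.
\end{equation*}
On the compact set $\Omega_{[0,T_0]}$, the reference solution is smooth and satisfies \eqref{spacelike} with a uniform margin. As long as $\tau\leq T_0$ and $\|W-\Wb\|_m\leq1$, Lemma~\ref{energy} gives $\|W-\Wb\|_m\leq C'\delta$, with $C'$ independent of $\delta$. For small $\delta$, the solution $W$ keeps half of the margin in \eqref{spacelike}. By Lemmas~\ref{local} and \ref{continuation}, it exists up to time $T_0$ and obeys this bound. After decreasing $\delta$, we have $C'\delta\leq\ep$, and \eqref{late-data} holds with $\delta_1$ in place of $\delta$. Proposition~\ref{late} completes the proof.
\end{proof}

\section{A Collapsing Vacuum Core}\label{core}

Let $d\geq10$ and $p=d-3\geq7$. Let $g_\Sbb$ be the unit round metric on $\Sbb^p$, and let $g_\Hbb$ be the metric on $\Hbb^3$ of sectional curvature $-\kappa$, where $\kappa=p(p-1)/6$. The product metric
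\begin{equation*}
    h_0=g_\Sbb+g_\Hbb
\end{equation*}
is scalar-flat, so $(h_0,0)$ are vacuum data.

\subsection{The reduced equations}
We seek the development in the form
\begin{equation}\label{model}
    \bar g=-N^2d\tau^2+a(\tau)^2g_\Sbb+b(\tau)^2g_\Hbb,\qquad N=a^pb^3,
\end{equation}
for which $\Box_{\bar g}\tau=0$. Set
\begin{equation*}
    \alpha=-a'/a,\qquad \beta=b'/b,\qquad z=N/a,\qquad y=a^2/b^2.
\end{equation*}
Then $K=\diag(\alpha I_p,-\beta I_3)$ and $\theta=p\alpha-3\beta$. Equation \eqref{K-exact} becomes
\begin{equation}\label{ODE}
    \alpha'=(p-1)z^2,\qquad 3\beta'=p(p-1)yz^2,
\end{equation}
and we solve it with $a=b=1$ and $\alpha=\beta=0$ at $\tau=0$. With $w=\theta-\alpha$, it follows that
\begin{equation}\label{ODE2}
\begin{aligned}
    z'&=-wz,& w'&=(p-1)(p-1-py)z^2,\\
    y'&=-2(\alpha+\beta)y,& \theta'&=p(p-1)(1-y)z^2.
\end{aligned}
\end{equation}
The momentum constraint holds trivially. The Hamiltonian constraint is
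\begin{equation}\label{Ham}
    p(p-1)(1-y)z^2+\theta^2-p\alpha^2-3\beta^2=0.
\end{equation}
Its left side vanishes initially and has zero derivative by \eqref{ODE}--\eqref{ODE2}. Hence $\bar g$ is a vacuum metric.

\subsection{The particle horizon}
\begin{lem}\label{horizon}
The solution exists for all $\tau\geq0$, and $\int_0^\infty z\,d\tau<7/8$.
\end{lem}

\begin{proof}
For $\tau>0$, the functions $\alpha$ and $\beta$ are positive and increasing. So $y<1$ is decreasing, and $\theta$ is positive and increasing. In particular, $N\leq1\leq b$ and $yz^2=N^2/b^2\leq1$. It follows that $w'\geq-p(p-1)$ and $z\leq\exp(p(p-1)\tau^2/2)$. By \eqref{ODE}, $\alpha$ and $\beta$ are bounded on bounded intervals, which gives global existence.

Introduce
\begin{equation*}
    \xi=(p-1)\int_0^\tau z,\qquad \omega=\frac{w}{(p-1)z},\qquad v=\frac{3\beta}{(p-1)z},\qquad \mu=\frac{p}{p-1}\in\Bigl(1,\frac76\Bigr].
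\end{equation*}
Then $\omega=v=0$ at $\xi=0$, and \eqref{ODE}--\eqref{ODE2} give
\begin{equation}\label{Riccati}
    \frac{d\omega}{d\xi}=1-\mu y+\omega^2,\qquad \frac{dv}{d\xi}=\mu y+\omega v,\qquad \frac{d}{d\xi}\frac1y\geq\frac{2v}{3y}.
\end{equation}
Let $[0,\xi_*)$ be the range of $\xi$. Since $p-1\geq6$, it suffices to prove that $\xi_*<21/4$, and we may assume $\xi_*>2$.

On $[0,2]$, we have $d\omega/d\xi\geq-1/6$, so $\omega\geq-1/3$. As $y$ decreases, the second equation in \eqref{Riccati} gives
\begin{equation*}
    v(\xi)\geq y(\xi)\int_0^\xi\ex^{-(\xi-\xi')/3}\,d\xi'\geq y(\xi)\Bigl(\xi-\frac{\xi^2}{6}\Bigr).
\end{equation*}
The third relation then gives $1/y(2)\geq1+\frac23\bigl(2-\frac49\bigr)>2$. Consequently, $d\omega/d\xi\geq\frac5{12}+\omega^2$ on $[2,\xi_*)$, and
\begin{equation*}
    \xi_*\leq2+\int_{-1/3}^\infty\frac{d\omega}{\frac5{12}+\omega^2}\leq2+\frac45+\frac\pi2\sqrt{\frac{12}{5}}<\frac{21}{4}.\qedhere
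\end{equation*}
\end{proof}

\subsection{The limiting exponents}
\begin{lem}\label{limit}
As $\tau\to\infty$, the function $z$ decays exponentially, and $\theta$ and $w$ have positive limits. Moreover, $K/\theta\to\diag(q_+I_p,q_-I_3)$, where
\begin{equation}\label{qpm}
    q_+=\frac1d\Bigl(1+3\sqrt{\frac{d-1}{3p}}\Bigr),\qquad q_-=\frac1d\Bigl(1-p\sqrt{\frac{d-1}{3p}}\Bigr).
\end{equation}
These are sub-critical Kasner exponents.
\end{lem}

\begin{proof}
Since $\alpha+\beta$ is positive and increasing, $y\to0$. Hence $w$ is eventually increasing. It must become positive, since otherwise $z$ would eventually be non-decreasing, contrary to Lemma~\ref{horizon}. So $z$ decays exponentially, and $\alpha$, $\beta$, $\theta$ and $w$ converge to positive limits. Let $q_+$ and $q_-$ be the limits of $\alpha/\theta$ and $-\beta/\theta$. By \eqref{Ham},
\begin{equation*}
    pq_++3q_-=1=pq_+^2+3q_-^2,\qquad q_-<0<q_+,
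\end{equation*}
and the unique solution is \eqref{qpm}. Sub-criticality means $2q_+-q_-<1$. This is equivalent to $(p+6)^2<3p(p+2)$, that is, to $(p-6)(p+3)>0$.
\end{proof}

\subsection{The core as a reference solution}
Fix a point $o\in\Sbb^p\times\Hbb^3$, and let $x$ be normal coordinates for $h_0$ at $o$. They are defined for $|x|<\pi$.

\begin{prop}\label{reference}
After a constant rescaling of $\tau$, the metric $\bar g$ defines a reference solution with exponents \eqref{qpm} and $\rho(0)=1$. The interior of $\Omega$ contains a trapped sphere, which lies in a slice $\{\tau=\tau_1\}$.
\end{prop}

\begin{proof}
Multiply $\tau$ by $\lim\theta$, and divide $N$, $z$, $\alpha$, $\beta$, $\theta$ and $w$ by the same constant. This leaves $\bar g$ and $\int z\,d\tau$ unchanged, and now $K\to\Kr=\diag(q_+I_p,q_-I_3)$. Fix $\sigma$ as in \eqref{subcrit} and define
\begin{equation*}
    \rho(\tau)=1-\int_0^\tau\Bigl(z(\tau')+\frac{\sigma}{16}\ex^{-\sigma\tau'}\Bigr)d\tau'.
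\end{equation*}
Then \eqref{rho-cond} holds, and $\rho_\infty>1/16$ by Lemma~\ref{horizon}.

On $\Bbl_1$, let $E_A^0$ be an $h_0$-orthonormal frame made of a local frame on $\Sbb^p$ and a frame on $\Hbb^3$. Dividing these by $a$ and $b$, respectively, solves \eqref{FW}. Thus $\bar e_A=zE_A^0$ for $A\leq p$, and $\bar e_A=z\sqrt y\,E_A^0$ for $A>p$. Since $|x|$ is the $h_0$-distance from $o$, the square root in \eqref{spacelike} is at most $z$, so \eqref{spacelike} holds. Also $\bar U=0$, while $\bar e$ and $\bar c$ are $O(z)$ in every $C^j$ norm. Hence $\|\Wb-\Wr\|_m\to0$.

Let $S$ be the geodesic sphere of radius $a/20$ about $o$ in the metric $\bar h(\tau)=a^2g_\Sbb+b^2g_\Hbb$. Since $\bar h\geq a^2h_0$, it lies in $\Bbl_{1/20}$. The metric $\bar h$ has injectivity radius $\pi a$ and sectional curvatures in $[-\kappa,a^{-2}]$. By Hessian comparison,
\begin{equation*}
    0<NH\leq(d-1)\bigl(20z+\sqrt\kappa\,N\bigr)\longrightarrow0\quad\text{as }\tau\to\infty.
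\end{equation*}
On the other hand, $N\tr_Sk\geq\theta-\alpha=w$, which has a positive limit. So $S$ is trapped for large $\tau$.
\end{proof}

\section{Asymptotically Flat Initial Data}

We now attach an exterior to the core by the parabolic method of \cite{Bartnik}, as developed for general foliations in \cite{SW,ST}. For the use of paths of metrics of positive scalar curvature in extension problems, see also \cite{CPM}.

\begin{prop}\label{extension}
There is a smooth scalar-flat metric $h_*$ on $\Rbb^d$ such that:
\begin{enumerate}[(a)]
    \item $h_*=h_0$ on $\Bbl_1$;
    \item $\partial^\af\bigl((h_*)_{ij}-\delta_{ij}\bigr)=O(|x|^{2-d-|\af|})$ as $|x|\to\infty$, for every $\af$;
    \item for some $c_*>0$ and all $\varrho>0$, the sphere $\{|x|=\varrho\}$ has mean curvature at least $c_*/\varrho$.
\end{enumerate}
\end{prop}

\begin{proof}
In polar coordinates, write $h_0=dr^2+r^2\mathsf{s}_r$. Here $\mathsf{s}_r$, $0\leq r\leq\pi/3$, is a smooth path of metrics on $\Sbb^{d-1}$, and $\mathsf{s}_0$ is the unit round metric.

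\step{The foliation.}
The sectional curvatures of $h_0$ are at most $1$, and its Ricci curvatures are at most $p-1=d-4$. For $0<r\leq\pi/3$, the principal curvatures of the geodesic sphere of radius $r$ are therefore at least $\cot r\geq1/\sqrt3$. By the Gauss equation and $R_{h_0}=0$, its scalar curvature is at least
\begin{equation*}
    \tfrac13(d-1)(d-2)-2(d-4)=\tfrac13(d^2-9d+26)>0.
\end{equation*}
So every $\mathsf{s}_r$ has positive scalar curvature.

Fix $1<r_1<r_2<\pi/3$. Choose a smooth function $\ell:[0,\infty)\to[0,\pi/3]$ with $\ell(r)=r$ for $r\leq r_2$ and $\ell(r)=0$ for $r\geq2$. Choose a smooth function $\chi\geq0$ with support in $(r_1,3)$, and set
\begin{equation*}
    f(r)=r\exp\int_0^r\chi,\qquad \mathsf{g}_r=f(r)^2\mathsf{s}_{\ell(r)},\qquad A_0=\tfrac12\partial_r\mathsf{g}_r,\qquad H_0=\tr_{\mathsf{g}_r}A_0.
\end{equation*}
The scalar curvature $R_r$ of $\mathsf{g}_r$ is positive. The function $H_0-(d-1)\chi$ does not depend on $\chi$, and it is positive for $r\leq r_2$ and for $r\geq2$. Taking $\chi$ large on $[r_2,2]$, we obtain $H_0>0$ for all $r>0$.

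\step{The scalar-flat metric.}
For a positive function $u$, the leaves of $h_*=u^2dr^2+\mathsf{g}_r$ have second fundamental form $A=A_0/u$ and mean curvature $H=H_0/u$. The Gauss equation and the variation formula for $H$ give
\begin{equation*}
    R_{h_*}=R_r-2u^{-1}(\partial_rH+\Delta_ru)-H^2-|A|^2,
\end{equation*}
where $\Delta_r$ is the Laplacian of $\mathsf{g}_r$. Hence $R_{h_*}=0$ if and only if
\begin{equation}\label{parabolic}
    H_0\,\partial_ru=u^2\Delta_ru+\bigl(\partial_rH_0+\tfrac12H_0^2+\tfrac12|A_0|^2\bigr)u-\tfrac12R_ru^3.
\end{equation}
We solve this parabolic equation for $r\geq1$ with $u=1$ at $r=1$. Since $h_0$ is scalar-flat, uniqueness gives $u=1$ on $[1,r_1]$. So $h_*$ is a smooth extension of $h_0|_{\Bbl_1}$.

On any bounded interval of existence, the maximum principle and $R_r>0$ bound $u$ from above. The zeroth order terms are then at least $-Cu$, so the maximum principle also bounds $u$ away from zero. The equation is thus uniformly parabolic with bounded coefficients. The Krylov--Safonov H\"older estimate, followed by the Schauder estimates \cite{Lieberman}, bounds all derivatives of $u$. Hence $u$ exists for all $r\geq1$.

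\step{Asymptotics.}
Identify the manifold with $\Rbb^d$ by using $\varrho=f(r)$ as the radial coordinate. Since $f(r)=r$ for $r\leq r_1$, property (a) holds. For $r\geq3$, we have $h_*=\tilde u^2d\varrho^2+\varrho^2\mathsf{s}_0$ with $\tilde u=u/f'$. In this form, \eqref{parabolic} reads
\begin{equation}\label{round}
    (d-1)\varrho\,\partial_\varrho\tilde u=\tilde u^2\Delta_{\mathsf{s}_0}\tilde u+\tfrac12(d-1)(d-2)(\tilde u-\tilde u^3).
\end{equation}
Equation \eqref{round} has the solutions $(1-\mathsf{m}\varrho^{2-d})^{-1/2}$, and by varying the constant $\mathsf{m}$ they attain every positive value at $\varrho=f(3)$. Comparison with two of them gives $|\tilde u-1|\lesssim\varrho^{2-d}$. We may view \eqref{round} as a homogeneous linear equation for $\tilde u-1$, uniformly parabolic in the time $\log\varrho$. Interior estimates on unit intervals bound all derivatives of its coefficients, and then show that all derivatives of $\tilde u-1$ in $\log\varrho$ and along the sphere are $O(\varrho^{2-d})$. This proves (b). Finally, $\varrho H$ is positive and tends uniformly to $d-1$, both as $\varrho\to0$ and as $\varrho\to\infty$. This proves (c).
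\end{proof}

\section{Stable Collapse to a Spacelike Singularity}

\subsection{Physical quantities in terms of the rescaled variables}
Let $\Rv$ denote the curvature tensor of $g$, and let the index $0$ refer to $N^{-1}\dtau$. The Gauss and Codazzi equations, the identity $\Rv_{A0B0}=\Rv_{ACBC}$, which holds in vacuum, and \eqref{geom} give
\begin{equation}\label{curv}
\begin{aligned}
    N^2\Rv_{ABCD}&=K_{AC}K_{BD}-K_{AD}K_{BC}+e*\partial Z+Z*Z,\\
    N^2\Rv_{A0B0}&=\theta K_{AB}-K_{AC}K_{CB}+e*\partial Z+Z*Z,\\
    N^2\Rv_{ABC0}&=e*\partial K+K*Z.
\end{aligned}
\end{equation}
For a symmetric matrix $K$, define
\begin{equation*}
    \Fc(K)=2\bigl(|K|^4-|K^2|^2\bigr)+4\bigl|(\tr K)K-K^2\bigr|^2.
\end{equation*}
If the eigenvalues of $K$ are sub-critical Kasner exponents $q_A$, then
\begin{equation*}
    \Fc(K)=4\sum_{A<B}q_A^2q_B^2+4\sum_Aq_A^2(1-q_A)^2>0.
\end{equation*}

\begin{defn}\label{sing-def}
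A development $(M,g)$ has a \textit{spacelike Kasner singularity} if it contains a coordinate domain
\begin{equation*}
    \Uc=\{(\tau,x):\tau>T_1,\ |x|<\rho_\infty-\ex^{-\sigma\tau}\},\qquad \rho_\infty,\sigma>0,
\end{equation*}
on which \eqref{gauge} holds, with the following properties.
\begin{enumerate}[(i)]
    \item The mean curvature of the slices satisfies $\tr k\gtrsim\ex^{\tau/2}$. In an orthonormal frame,
    \begin{equation*}
        k_{AB}/\tr k=\Kc_{AB}(x)+O(\ex^{-2\sigma\tau}),
    \end{equation*}
    where $\Kc\in C^1(\Bbl_{\rho_\infty})$ and the eigenvalues of each $\Kc(x)$ are sub-critical Kasner exponents.
    \item The Kretschmann scalar blows up:
    \begin{equation*}
        \Rv_{abcd}\Rv^{abcd}=(\tr k)^4\bigl(\Fc(\Kc(x))+O(\ex^{-2\sigma\tau})\bigr).
    \end{equation*}
    \item Every future inextendible causal curve in $M$ that starts in $\Uc$ remains in $\Uc$ and has finite length. Along it, $\tau\to\infty$ and $x$ converges to a point of $\{|x|<\rho_\infty\}$. Every point of this open ball is such a limit.
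    \item Let $\lambda$ and $\lambda'$ be future inextendible timelike curves in $M$, and let $\lambda$ meet $\Uc$. Then $I^-(\lambda)\subset I^-(\lambda')$ if and only if $\lambda'$ meets $\Uc$ and has the same limit as $\lambda$.
\end{enumerate}
\end{defn}

By (iv), the points of the causal boundary \cite{GKP} that are reached through $\Uc$ are parametrized by an open $d$-ball, and none of them lies in the causal past of another boundary point. This is the sense in which the singularity is spacelike. By (iii), no signal from $\Uc$ reaches infinity. By (ii), none of these curves can be continued into a $C^2$ extension of $M$.

\begin{prop}\label{singularity}
In Theorem~\ref{stability}, let $\ep$ be sufficiently small, and suppose that the data are the restriction of vacuum data $(\Sigma,h,k)$ to a coordinate ball $\Bbl_{\rho(0)}\subset\Sigma$. Then $\Omega\cap\{|x|<\rho(\tau)\}$ embeds isometrically in the maximal development $M$ of $(\Sigma,h,k)$, and $M$ has a spacelike Kasner singularity with $|\Kc-\Kr|\lesssim\ep$.
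\end{prop}

\begin{proof}
By \eqref{spacelike}, every past inextendible causal curve in $\Omega\cap\{|x|<\rho(\tau)\}$ reaches the open initial ball. The proof of Lemma~\ref{local} also extends $g$ as a vacuum metric to a past domain of dependence of this ball. The union of the two regions is a globally hyperbolic development of the open ball. It embeds in $M$ by Lemma~\ref{embedding}.

\step{Asymptotics and curvature blow-up.}
For large $\tau$, we have $|K-\Kr|\lesssim\ep$, so $\theta\geq1/2$. By \eqref{ev-e}, $N\lesssim\ex^{-\tau/2}$, and thus $\tr k=\theta/N\gtrsim\ex^{\tau/2}$. By \eqref{decay}, $K$ converges in $H^s(\Bbl_{\rho_\infty})$, at the rate $\ex^{-2\sigma\tau}$, to a limit $K_\infty$. Set $\Kc=K_\infty/\tr K_\infty$. The Hamiltonian constraint, \eqref{geom} and \eqref{decay} give
\begin{equation*}
    |K|^2-\theta^2=N^2R_h=O(\ex^{-2\sigma\tau}).
\end{equation*}
Hence $\tr\Kc=|\Kc|^2=1$. Since $|\Kc-\Kr|\lesssim\ep$, the eigenvalues are sub-critical for small $\ep$. This proves (i). By \eqref{curv} and \eqref{decay},
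\begin{equation*}
    N^4\Rv_{abcd}\Rv^{abcd}=\Fc(K)+O(\ex^{-2\sigma\tau}).
\end{equation*}
As $\Fc$ is homogeneous of degree four, (ii) follows.

\step{Causal curves.}
Choose $T_1$ so large that the above bounds hold and $|e|<\sigma\ex^{-\sigma\tau}$ for $\tau\geq T_1$. A causal curve, parametrized by $\tau$, satisfies
\begin{equation}\label{causal}
    \dot x^i=v^A(\tau)\,e_A^i(\tau,x),\qquad |v|\leq1,
\end{equation}
with $|v|<1$ if it is timelike. Therefore $|\dot x|<\sigma\ex^{-\sigma\tau}$, and $|x|+\ex^{-\sigma\tau}$ decreases. While $\tau$ is bounded, a future directed causal curve starting in $\Uc$ stays in a compact subset of $\Uc$. If it is inextendible, then $\tau\to\infty$ along it, and $x$ converges to a point $x_\infty$ with $|x_\infty|<\rho_\infty$. By (ii), it has no endpoint in $M$ as $\tau\to\infty$, so it never leaves $\Uc$. Its length is at most $\int N\,d\tau<\infty$. The curves of constant $x$ realize every limit. This proves (iii).

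\step{Spacelike character.}
Suppose that $I^-(\lambda)\subset I^-(\lambda')$. Every point $(\tau,x(\tau))$ of $\lambda$ in $\Uc$ is joined to $\lambda'$ by a future directed timelike curve. By (iii), $\lambda'$ meets $\Uc$. By \eqref{causal}, its limit is within $\ex^{-\sigma\tau}$ of $x(\tau)$. Letting $\tau\to\infty$, we see that the limits agree.

Conversely, let $\lambda=(\tau,x(\tau))$ and $\lambda'=(\tau,\tilde x(\tau))$ have the same limit $x_\infty$, and let $v$ be the velocity of $\lambda$ in \eqref{causal}. Fix a large $\tau_0$. For $T>\tau_0+1$, solve \eqref{causal} backwards in time with this $v$ and with the final value $x_T(T)=\tilde x(T)$. The solution stays within $\ex^{-\sigma\tau}$ of $x_\infty$, so it defines a timelike curve in $\Uc$ on $[\tau_0+1,T]$. Since $|e|_1$ is integrable in time, Gr\"onwall's inequality gives
\begin{equation*}
    |x_T(\tau_0+1)-x(\tau_0+1)|\lesssim|\tilde x(T)-x(T)|\longrightarrow0\quad\text{as }T\to\infty.
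\end{equation*}
For large $T$, this curve thus starts in the open set $I^+(\lambda(\tau_0))$, and it ends on $\lambda'$. Hence $\lambda(\tau_0)\in I^-(\lambda')$ for all large $\tau_0$, which proves (iv).
\end{proof}

\subsection{Localized stability of the vacuum Kasner metrics}
\begin{cor}\label{Kasner-cor}
Let $q_A$ be sub-critical Kasner exponents with maximum $q_{\max}$, and let $\rho_0>(1-q_{\max})^{-1}$. There exist $m$ and $\delta>0$ with the following property. If vacuum data $(\Sigma,h,k)$ contain a coordinate ball $\Bbl_{\rho_0}$ on which
\begin{equation*}
    \|h_{ij}-\delta_{ij}\|_{H^{m+1}(\Bbl_{\rho_0})}+\|k_{ij}-\Kr_{ij}\|_{H^m(\Bbl_{\rho_0})}<\delta,
\end{equation*}
then their maximal development has a spacelike Kasner singularity.
\end{cor}

\begin{proof}
The metric \eqref{Kasner} satisfies \eqref{gauge}, with $\bar K=\Kr$, $\bar Z=0$ and $\bar e_A=\ex^{-(1-q_A)\tau}\partial_A$. Define $\rho$ by $\rho(0)=\rho_0$ and $-\rho'=\ex^{-(1-q_{\max})\tau}+\eta\ex^{-\sigma\tau}$. For small $\eta$, we have $\rho_\infty>0$, and \eqref{Kasner} is a reference solution. Gauge the data by taking $N=1$ and applying the Gram--Schmidt process to $\partial_1,\dots,\partial_d$. Then $\|W-\Wb\|_m\lesssim\delta$ at $\tau=0$, and Theorem~\ref{stability} and Proposition~\ref{singularity} apply.
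\end{proof}

\subsection{The main theorem}
\begin{thm}\label{main-thm}
Let $d=n-1\geq10$, and let $h_*$ be the asymptotically flat, scalar-flat metric of Proposition~\ref{extension}. There exist $m$ and $\delta>0$ with the following property. Suppose that $(\Rbb^d,h,k)$ are smooth vacuum data with
\begin{gather}
    \|h-h_*\|_{H^{m+1}(\Bbl_1)}+\|k\|_{H^m(\Bbl_1)}<\delta,\label{small-1}\\
    \sup_{\Rbb^d}\Bigl(|h-h_*|+(1+|x|)\bigl(|\partial(h-h_*)|+|k|\bigr)\Bigr)<\delta,\label{small-2}
\end{gather}
and let $(M,g)$ be their maximal globally hyperbolic development. Then the following hold:
\begin{enumerate}[(a)]
    \item The metric $h$ is complete, and every closed embedded hypersurface in $\Rbb^d$ has a point at which $\Theta_-<0<\Theta_+$. In particular, the data contain no trapped, antitrapped or marginally trapped surface.
    \item The future of the initial slice contains a trapped sphere.
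    \item $(M,g)$ has a spacelike Kasner singularity in the sense of Definition~\ref{sing-def}. Its exponents tend uniformly to \eqref{qpm} as $\delta\to0$.
\end{enumerate}
Statements (b) and (c) require only \eqref{small-1}.
\end{thm}

\begin{rem}
Conditions \eqref{small-1} and \eqref{small-2} hold for $(h_*,0)$. They are open in each of the usual weighted Sobolev or H\"older topologies on asymptotically flat data that controls sufficiently many derivatives.
\end{rem}

\subsection{Proof of Theorem~\ref{main-thm}}
Let $\Wb$ be the reference solution of Proposition~\ref{reference}, with lapse $\bar N$, and let $m$ be given by \eqref{m-fix}.

\step{Absence of initial trapped surfaces.}
For small $\delta$, the metric $h$ is uniformly equivalent to the Euclidean metric, and so it is complete. The mean curvature of a coordinate sphere has the form
\begin{equation*}
    H=|x|^{-1}F_1(h,x/|x|)+F_2(h,x/|x|)\cdot\partial h,
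\end{equation*}
with smooth $F_1$ and $F_2$. By \eqref{small-2} and Proposition~\ref{extension}(b),(c), the sphere $\{|x|=\varrho\}$ therefore satisfies
\begin{equation}\label{untrapped}
    H-|\tr_Sk|\geq\frac{c_*-C\delta}{\varrho}>0
\end{equation}
for all $\varrho>0$, provided $\delta$ is small. Now let $S$ be any closed embedded hypersurface. At a point where $|x|$ is largest, $S$ touches a coordinate sphere from inside. There the two have the same tangent space and outward normal, and the mean curvature of $S$ is at least that of the sphere. By \eqref{untrapped}, $\Theta_-<0<\Theta_+$ at this point. This proves (a).

\step{Formation of the singularity.}
On $\Bbl_1$, we have $h_*=h_0$, so $(h_*,0)$ are the data of the reference solution. Gauge $(h,k)$ by taking $N=\bar N(0)$ and applying the Gram--Schmidt process to $E_A^0$. The variables $W(0)$ depend smoothly on $h$, $\partial h$ and $k$. So \eqref{small-1} gives $\|W-\Wb\|_m\lesssim\delta$ at $\tau=0$. Given a small $\ep>0$, Theorem~\ref{stability} and Proposition~\ref{singularity} apply once $\delta$ is small enough. This proves (c).

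\step{Formation of a trapped sphere.}
Let $\tau_1$ be as in Proposition~\ref{reference}. We have $\|W-\Wb\|_s\leq\ep$ on $[0,\tau_1]$, and hence $\|\log(N/\bar N)\|_s\lesssim\ep$ there by \eqref{ev-e}. Since $h^{-1}=N^{-2}e_A\otimes e_A$ and $k_{AB}=K_{AB}/N$, the data induced on $\{\tau=\tau_1\}$ differ from those of $\bar g$ by $O(\ep)$ in $C^1$. For small $\ep$, the trapped sphere of Proposition~\ref{reference} remains trapped. It lies in $M$ by Proposition~\ref{singularity}. This proves (b) and completes the proof. \qed

\appendix

\section{Developments of Subsets of the Data}

The following consequence of \cite{CBG} is well known. We include a proof for completeness.

\begin{lem}\label{embedding}
Let $M$ be the maximal development of vacuum data on $\Sigma$, and let $\Oc\subset\Sigma$ be open and connected. Every globally hyperbolic vacuum development of the data on $\Oc$ embeds isometrically in $M$, by a map that preserves time orientation and fixes $\Oc$.
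\end{lem}

\begin{proof}
It suffices to embed the maximal development $M'$ of $\Oc$. The domain of dependence $\Dc$ of $\Oc$ in $M$ is a development of $\Oc$, so there is an embedding $\psi:\Dc\to M'$. Glue $M$ and $M'$ along $\psi$ to obtain $\tilde M$.

To prove that $\tilde M$ is Hausdorff, let $y_j\in\Dc$ satisfy $y_j\to y\in M$ and $\psi(y_j)\to y'\in M'$. We must show that $y\in\Dc$. After passing to a subsequence and possibly reversing time, we may assume $y_j\in J^+(\Sigma)$. Choose $y''\in I^+(y')$, and let $L=J^-(y'')\cap\Oc$, which is compact. Causal curves from $\Sigma$ to $y_j$ lie in $\Dc$, so $J^-(y_j)\cap\Sigma\subset L$ for large $j$. If $y\in\Sigma$, then $y$ is a limit of points of these sets, so $y\in L\subset\Dc$. Otherwise, each point of $I^-(y)\cap\Sigma$ lies in $I^-(y_j)$ for large $j$, and hence in $L$. Taking closures gives $J^-(y)\cap\Sigma\subset L$, so again $y\in\Dc$.

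Let $\lambda$ be an inextendible timelike curve in $\tilde M$. Each maximal segment of $\lambda$ in $M$ or in $M'$ is inextendible there, so $\lambda$ meets $\Sigma$. The complement of $\Sigma$ is the disjoint union of an open future part and an open past part, and $\lambda$ can cross only from the past part to the future part. So it meets $\Sigma$ exactly once. Thus $\tilde M$ is a development of $\Sigma$. It embeds in $M$, and therefore so does $M'$.
\end{proof}

\section{Calculus Inequalities}\label{calculus}

Let $u,v$ be smooth on a ball whose radius lies in a fixed compact subset of $(0,\infty)$. For $j\geq1$, $|\af|\leq j$ and $m>s+1$,
\begin{align}
    \|uv\|_j&\lesssim|u|_0\|v\|_j+\|u\|_j|v|_0,\label{moser}\\
    \|\partial^\af(uv)-u\,\partial^\af v\|_0&\lesssim|u|_1\|v\|_{j-1}+\|u\|_j|v|_0,\label{commutator}\\
    \|u\|_{s+1}&\lesssim\|u\|_s^{1-\frac1{m-s}}\|u\|_m^{\frac1{m-s}}.\label{interp}
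\end{align}
These estimates and Sobolev's inequality follow from their counterparts on $\Rbb^d$ \cite[Ch.~13]{Taylor}, by scaling to the unit ball and applying a total extension operator \cite[Ch.~5]{Adams}. The constants are therefore uniform in the radius.

\end{document}
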